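\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}
\usepackage[parfill]{parskip}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\W}{\mathcal W}
\newcommand{\nuG}{\nu_{\mathcal G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\psl}{\mathrm{PSL}_2\R}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{cora}[thma]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
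\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\title[Exponential equidistribution for DT representations]{Exponential equidistribution for Deroin--Tholozan representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a single random mapping class equidistributes any measure of positive dimension on a Deroin--Tholozan component, exponentially fast. For an arbitrary initial measure, the error is bounded by a power of the largest mass of a small ball. This holds for any number of punctures and every finitely supported generating random walk. It follows that the law of the walk converges to the Goldman measure at an exponential rate from all starting points outside a set of Hausdorff dimension zero. The proof applies to any group of symplectomorphisms that contains enough twists, and it assumes no expansion.
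\end{abstract}

\maketitle

\section{Introduction}
\subsection{Motivations and results}
The action of a mapping class group on a compact character variety is a non-linear relative of the action of $\mathrm{SL}_d\Z$ on a torus. On the torus, stationary measures are classified and random walks equidistribute at a known rate \cite{BFLM,BQ}. We establish a rate of equidistribution on the character varieties of \emph{Deroin--Tholozan} (DT) representations. These \emph{DT components} are compact components of relative $\psl$-character varieties of a sphere $S$ with $n\geq4$ punctures. Each is symplectomorphic to $\mathbb{CP}^{n-3}$ \cite{DT}, and the pure mapping class group $\PMod(S)$ preserves its normalized symplectic volume, the \emph{Goldman measure} $\nuG$.

Maret proved that $\nuG$ is ergodic \cite{Maret}. Infinite orbits are dense by Bouilly--Faraco--Maret \cite{BFM}, and the finite ones are listed by Bronstein--Maret \cite{BrM}. Invariant measures are the subject of the recent paper of Bouilly--Maret \cite{BM}, who ask about random walks. For $n=4$ and walks driven by the three Vieta involutions, stationary measures were classified by Cantat--Dupont--Martin-Baillon \cite{CDM}.

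Call a probability measure $\mu$ on $\PMod(S)$ \emph{admissible} if its support is finite and generates, as a semigroup, a group $\Gamma$ that contains a non-trivial power of every Dehn twist. For instance, $\Gamma$ may be $\PMod(S)$ or any subgroup of finite index, and the weights of $\mu$ are arbitrary. We fix a Riemannian metric and write $\W(\nu,\nu')$ for the Wasserstein distance, the supremum of $|\int f\,d\nu-\int f\,d\nu'|$ over $1$-Lipschitz functions $f$.

\begin{thma}\label{thm:A}
Let $X$ be a DT component and let $\mu$ be admissible. There are $C,\zeta>0$ such that, for every probability measure $\nu$ on $X$, every $r\in(0,1/2]$ and every integer $k\geq C\log(1/r)$,
\begin{equation}\label{eq:main}
\int \W(g_*\nu,\nuG)\,d\mu^{*k}(g)\;\leq\; C\Big(\sup_{x\in X}\nu\big(B(x,r)\big)\Big)^{\zeta}.
\end{equation}
\end{thma}

The distance in \eqref{eq:main} sits inside the integral. So the theorem describes the image of $\nu$ under one typical mapping class, which is stronger than describing the average $\mu^{*k}*\nu$. The only information required about $\nu$ concerns a single scale.

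\begin{cora}\label{cor:B}
Let $X$ and $\mu$ be as above, and let $g_1,g_2,\ldots$ be independent with law $\mu$.
\begin{enumerate}
\item If a probability measure $\nu$ satisfies $\nu(B(x,r))\leq Ar^s$ for some $A,s>0$ and all $x,r$, then almost surely $(g_k\cdots g_1)_*\nu$ converges to $\nuG$ exponentially fast. This applies for example to normalized length on a smooth arc.
\item For all $x$ outside a set of Hausdorff dimension zero, $\mu^{*k}*\delta_x$ converges to $\nuG$ exponentially fast.
\item There are $C',\zeta'>0$ such that every non-empty finite set $Z\subset X$ has an image under $\Gamma$ that is $C'|Z|^{-\zeta'}$-dense.
\item If $\Gamma x$ is infinite, then $\mu^{*k}*\delta_x\to\nuG$. An ergodic $\mu$-stationary probability measure is either $\nuG$ or uniform on a finite orbit.
\end{enumerate}
\end{cora}

Item (3) is a polynomial form of the property discovered by Glasner for dilations of the circle \cite{Glasner}. Item (4) answers the question of \cite{BM} for finitely supported walks. We do not know whether the exceptional set in (2) consists only of finite orbits; the corresponding difficulty for general diffeomorphisms is discussed in \cite{BZ}. Our constants come in part from compactness arguments and are not explicit.

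We use only one property of DT components: Dehn twists act on them as an \emph{irreducible family of twists} (Definition~\ref{def:twist}). Theorem~\ref{thm:A} is thus a case of the following statement.

\begin{thma}\label{thm:C}
Let $X$ be a closed connected symplectic manifold with normalized volume $\nuG$. Let $\mu$ be a finitely supported probability measure on its smooth symplectomorphisms. Assume that the semigroup generated by $\supp\mu$ is a group $\Gamma$ containing an irreducible family of twists. Then the conclusions of Theorem~\ref{thm:A} and Corollary~\ref{cor:B} hold.
\end{thma}

The closest general result is due to B\'enard--Zhang \cite{BZ}, who carry the multislicing method of B\'enard--He \cite{BH} from homogeneous spaces to diffeomorphisms. They obtain equidistribution in law, by largely quantitative arguments, under gap and pinching conditions imposed at every point. The rigidity theorems of Brown--Eskin--Filip--Rodriguez Hertz \cite{BEFRH} likewise assume uniform expansion, or the absence of invariant subbundles with negative sum of Lyapunov exponents. Such hypotheses constrain stationary measures that have not yet been identified. Dehn twists do not verify them directly, because a twist need not be recurrent for a measure that is merely stationary. Our proof starts from information about $\nuG$ alone, and uniform expansion is one of its outputs.

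\subsection{Strategy of the proof}
Following \cite{BH,BZ}, we raise the dimension of a measure by multislicing and then conclude with a spectral gap. The dimension increases as long as the walk visits \emph{regular} points, where the derivative behaves as it does at a $\nuG$-typical point. The problem is to prove that the walk visits regular points at all. We solve it in two steps.
\begin{enumerate}
\item Regularity sustains itself. If a measure of positive dimension has visited regular points up to some time, then soon afterwards it is exponentially close to $\nuG$, so it goes on visiting regular points. The probability of a first failure therefore decays exponentially (Claim~\ref{claim:first-failure}).
\item Twists start the process. Averaging over long stretches of twist orbits brings part of a measure close to an absolutely continuous one, while keeping a uniform bound on the mass of balls (Proposition~\ref{prop:spread}).
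\end{enumerate}
The words used in the second step have a tiny probability for $\mu$, but a positive one, and this is enough to identify all stationary measures. Information about one well-chosen walk is also transferred to all walks in \cite{abelian}, for automorphisms of compact abelian groups. Once stationary measures are known, we obtain large deviation estimates for every initial measure of finite energy. A second use of multislicing then gives \eqref{eq:main}.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects definitions and quoted results. Section~\ref{sec:irreducible} reduces Theorem~\ref{thm:A} to Theorem~\ref{thm:C}, and all later sections take place in the setting of Theorem~\ref{thm:C}. Section~\ref{sec:twists} contains the arguments involving twists. Regular points are studied in Section~\ref{sec:regular} and used in Section~\ref{sec:increase}. Stationary measures are treated in Section~\ref{sec:stationary}, and the proofs are completed in Section~\ref{sec:proof}. A rescaling of the multislicing theorem is left to Appendix~\ref{apx}.

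\section{Preliminaries}\label{sec:prelim}
\subsection{Twists}
Let $(X,\omega)$ be a closed connected symplectic manifold of dimension $d\geq2$.

\begin{defn}\label{def:twist}
Let $\varphi^t$, $t\in\R/2\pi\Z$, be a smooth circle action on $X$ with generating vector field $\xi$. Let $h$ be a function such that $dh$ is a non-zero constant multiple of $\omega(\xi,\cdot)$. The symplectomorphism $\tau(x)=\varphi^{h(x)}(x)$ is called a \emph{twist}.

A countable family of twists $\tau_i$, with data $(\varphi_i,\xi_i,h_i)$, is \emph{irreducible} if, at every $x\in X$, the only subspaces of $T_xX$ invariant under all the maps
\[
N_{i,x}\colon v\mapsto dh_i(v)\,\xi_i(x)
\]
are $0$ and $T_xX$.
\end{defn}

A subspace $V$ is invariant under $N_{i,x}$ exactly when it contains $\xi_i(x)$ or is $\omega$-orthogonal to it. In particular, the vectors $\xi_i(x)$ of an irreducible family span $T_xX$. The function $h_i$ is $\varphi_i$-invariant, so
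\begin{equation}\label{eq:twist-derivative}
D_x\tau_i^k=D_x\varphi_i^{kh_i(x)}\circ(\mathrm{Id}+kN_{i,x}).
\end{equation}
A non-trivial power of a twist is a twist with the same vector field. Passing to such powers therefore preserves irreducibility.

\subsection{DT representations}
Prescribe elliptic conjugacy classes at the punctures of $S$, with rotation angles in $(0,2\pi)$ whose sum is less than $2\pi$ or more than $2\pi(n-1)$. The corresponding relative $\psl$-character variety has a compact component $X$, the DT component. With the Goldman form, it is a closed connected symplectic manifold of dimension $2(n-3)$. For $[\rho]\in X$ and every non-peripheral simple closed curve $b$, the element $\rho(b)$ is a rotation, and its angle defines a smooth function $\vartheta_b\colon X\to(0,2\pi)$ \cite{DT}.

\begin{fact}[\cite{Goldman,DT}]\label{fact:flow}
Conjugating $\rho$ on one side of $b$ by the rotations about the fixed point of $\rho(b)$ defines a circle action on $X$, with vector field $\xi_b$. Its Hamiltonian is a non-zero constant multiple of $\vartheta_b$. The Dehn twist along $b$ acts as the associated twist with $h=\pm\vartheta_b$.
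\end{fact}

A presentation $\pi_1S=\langle c_1,\ldots,c_n: c_1\cdots c_n=1\rangle$ by simple loops around the punctures is called \emph{geometric}. Put $b_i=c_1\cdots c_{i+1}$ for $0\leq i\leq n-2$, so that $b_1,\ldots,b_{n-3}$ is a pants decomposition. Let $B_i$ and $C_i$ be the fixed points of $\rho(b_i)$ and $\rho(c_i)$.

\begin{fact}[{\cite[Theorem~B]{FM}}]\label{fact:chain}
For every $[\rho]\in X$, there is a geometric presentation for which the triangles $(B_i,C_{i+2},B_{i+1})$, $0\leq i\leq n-3$, are all non-degenerate.
\end{fact}

In such a triangle, the rotation at a vertex is the product of the reflections in the two adjacent sides. The interior angle is thus half the rotation angle, up to sign and modulo $\pi$.

\subsection{Random walks}
We use a metric that is a constant multiple of one compatible with $\omega$, scaled so that $X$ has diameter at most $1$. Let $\mathbf g=(g_1,g_2,\ldots)$ have law $\PP=\mu^{\mathbb N}$, and put $w_k=g_k\cdots g_1$ and $x_k=w_kx$. For a finite measure $m$ on $X$, we write $|m|$ for its mass, $gm$ for $g_*m$, and $\PP_m=m\otimes\PP$. Fix $L\geq1$ such that the first two derivatives of $w_k^{\pm1}$ are always bounded by $e^{Lk}$. The letter $C$ denotes constants that may depend on previously fixed parameters.

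The Markov operator is $Pf=\int f\circ g\,d\mu(g)$, on $X$ or on any bundle where $\Gamma$ acts. A probability measure $m$ is \emph{stationary} if $\mu*m=m$. If it is also ergodic, then $\PP_m$ is ergodic for the skew product over the shift. Distinct ergodic stationary measures are mutually singular. We often use Azuma's inequality: a martingale with bounded increments moves by more than $\eps k$ in $k$ steps with exponentially small probability.

\begin{fact}[Invariance principle \cite{Ledrappier,AV}]\label{fact:invariance}
Let $m$ be an ergodic $\Gamma$-invariant probability measure for which the Lyapunov exponents of $D_xw_k$ are all equal. Then every stationary measure on the projectivized tangent bundle that projects to $m$ is $\Gamma$-invariant.
\end{fact}

A measure $m$ is \emph{$(s,A)$-Frostman} if $|m|\leq1$ and $m(B(x,r))\leq Ar^s$ for all $x$ and $r$. For small $\delta$, fix a partition of $X$ into cells of diameter less than $\delta$ and volume at least $\delta^d/C$. The \emph{$\delta$-smoothing} of $m$ spreads the mass of each cell uniformly over that cell. A partition of unity at scale $\delta$ consists of at most $C\delta^{-d}$ functions $f_l$ with $\|f_l\|_{\Lip}:=\sup|f_l|+\Lip(f_l)\leq C/\delta$. For a probability measure $m$, it gives
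\begin{equation}\label{eq:partition}
\W(m,\nuG)\leq C\delta+\sum_l\Big|\int f_l\,dm-\int f_l\,d\nuG\Big|.
\end{equation}

\subsection{Multislicing}
For two $p$-planes $V,W$ in a Euclidean space, let $|\langle V,W\rangle|$ be the absolute value of the inner product of their unit $p$-vectors. The next statement is the measure version of the multislicing theorem, in the case where the charts are orthogonal maps.

\begin{thm}[{B\'enard--He \cite[Section~2]{BH}}]\label{thm:BH}
Given $1=r_1\geq\cdots\geq r_d=0$ and $\kappa>0$, there is $\eps_1>0$ such that the following holds for small $\delta$. Let $(e_1,\ldots,e_d)$ be a random orthonormal basis of $\R^d$, let $m$ be a measure on the unit ball, and let $\beta\in[\kappa,d-\kappa]$. Assume that, for all $r\in[\delta,1]$,
\begin{itemize}
\item $\PP\big(|\langle \mathrm{span}(e_1,\ldots,e_p),W\rangle|\leq r\big)\leq\delta^{-\eps_1}r^\kappa$ whenever $r_p>r_{p+1}$ and $W$ is a $p$-plane;
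\item $m(B(x,r))\leq\delta^{-\eps_1}r^\beta$ for all $x$.
\end{itemize}
Let $Q=\sum_i[0,\delta^{r_i}]e_i$. Then, with probability at least $1-\delta^{\eps_1}$, there is a set $E$ with $m(\R^d\setminus E)\leq\delta^{\eps_1}$ and $m(E\cap(x+Q))\leq\delta^{\eps_1}\mathrm{Leb}(Q)^{\beta/d}$ for all $x$.
\end{thm}

\section{Irreducibility of Dehn twists}\label{sec:irreducible}
\subsection{Overview}
The following proposition shows that Theorem~\ref{thm:C} applies to DT components.

\begin{prop}\label{prop:irreducible}
Dehn twists act on every DT component as an irreducible family of twists.
\end{prop}

That the vectors $\xi_b$ span each tangent space is also proved in \cite[Proposition~4.1]{BM}. We need in addition curves that connect consecutive pants curves. One averaging argument gives both.

\subsection{Connecting the pants curves}
Fix $[\rho]\in X$ and a presentation as in Fact~\ref{fact:chain}. All vector fields are evaluated at $[\rho]$.

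\begin{claim}\label{claim:connect}
Let $1\leq i\leq j\leq n-3$ with $j\leq i+1$. There is a simple closed curve $\gamma$, disjoint from the curves $b_l$ with $l\neq i,j$, such that $\omega(\xi_\gamma,\xi_{b_i})\neq0$ and $\omega(\xi_\gamma,\xi_{b_j})\neq0$.
\end{claim}
\begin{proof}
Consider the elements $\gamma=aa'$, where
\[
a=b_i^ka_0b_i^{-k},\quad a_0\in\{b_{i-1},c_{i+1}\},\qquad a'=b_j^{k'}a_0'b_j^{-k'},\quad a_0'\in\{c_{j+2},b_{j+1}^{-1}\}.
\]
For $k=k'=0$, this is a product of two geometric generators of the sub-sphere between $b_{i-1}$ and $b_{j+1}$, hence a non-peripheral simple curve of that sub-sphere. The other elements are its images under Dehn twists along $b_i$ and $b_j$.

We work in the hyperboloid model in $\R^{2,1}$. Let $Y,Y'$ be the fixed points of $\rho(a),\rho(a')$, and write $B=B_i$ and $B'=B_j$. The flow of $\xi_{b_i}$ rotates $Y$ about $B$ and fixes $Y'$. The flow of $\xi_{b_j}$ rotates $Y'$ about $B'$ and fixes $Y$. Along both flows, $\cos(\vartheta_\gamma/2)$ is a non-constant affine function of $\cosh\dist(Y,Y')=-\langle Y,Y'\rangle$. The two derivatives of $\vartheta_\gamma$ are therefore non-zero multiples of $\det(B,Y,Y')$ and $\det(B',Y,Y')$. We show that the product of these determinants has non-zero mean.

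By Fact~\ref{fact:chain}, $Y\neq B$ and $Y'\neq B'$. Rescale so that $Y=uB+y$ and $Y'=u'B'+y'$, with unit vectors $y\in B^\perp$ and $y'\in B'^\perp$. Take Ces\`aro means in $k$ and in $k'$, and give equal weights to the choices of $a_0$ and $a_0'$.

The number $u$ depends only on $a_0$, while $y$ rotates by $\vartheta=\vartheta_{b_i}\in(0,2\pi)$ as $k$ increases. Hence $uy$ has mean zero. View $y$ as a unit complex number. The two choices of $a_0$ give directions differing by $\pm\vartheta/2$ modulo $\pi$. So the mean of $y^2$ is a multiple of $1+e^{\pm\sqrt{-1}\vartheta}$ times the mean of $e^{2\sqrt{-1}k\vartheta}$. The first factor vanishes if $\vartheta=\pi$, and the second vanishes otherwise. Thus a quadratic form in $y$ has the same mean as over an orthonormal basis of $B^\perp$. The same holds for $u'$ and $y'$.

In the expansion of $\det(B,y,u'B'+y')\det(B',uB+y,y')$, each term containing $u$ or $u'$ is linear in $uy$ or in $u'y'$, so it has mean zero. What remains is $\det(B,y,y')\det(B',y,y')$. Let $\ell=\dist(B,B')$, and take orthonormal bases $(e,f)$ of $B^\perp$ and $(e,f')$ of $B'^\perp$ with
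\[
B'=\cosh\ell\,B+\sinh\ell\,f,\qquad f'=\sinh\ell\,B+\cosh\ell\,f.
\]
The pairs $(e,e)$ and $(f,f')$ contribute $0$, and the pairs $(e,f')$ and $(f,e)$ contribute $\cosh\ell$ each. The mean is $\frac12\cosh\ell>0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:irreducible}]
Disjoint curves have $\omega$-orthogonal vector fields. So the case $j=i$ of the claim gives curves $\gamma_i$ for which the matrix $\omega(\xi_{b_l},\xi_{\gamma_i})$ is diagonal and invertible, and the vectors $\xi_{b_i},\xi_{\gamma_i}$ form a basis. A non-zero invariant subspace $V$ is not $\omega$-orthogonal to the whole basis, so it contains one of its vectors. Whenever $\xi_b\in V$ and $\omega(\xi_b,\xi_{b'})\neq0$, we also have $\xi_{b'}\in V$. Using both cases of the claim, we find that $V$ contains the whole basis.
\end{proof}

\section{Averaging along twists}\label{sec:twists}
\subsection{Overview}
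From here on, $X$, $\mu$, $\Gamma$ and the twists $\tau_i$ are as in Theorem~\ref{thm:C}. This section has two goals.

\begin{prop}\label{prop:gap}
There is $\gamma\in(0,1)$ such that, for all real $f,u\in L^2(\nuG)$ with $\int f\,d\nuG=0$,
\[
\E\Big|\int f(w_kx)u(x)\,d\nuG(x)\Big|^2\leq Ce^{-\gamma k}\|f\|_2^2\|u\|_2^2.
\]
In particular, $P$ has spectral radius less than $1$ on functions of mean zero, and $\nuG$ is ergodic.
\end{prop}

\begin{prop}\label{prop:spread}
\leavevmode
\begin{enumerate}
\item An ergodic $\Gamma$-invariant probability measure without atoms equals $\nuG$.
\item Let $m$ be a non-zero Frostman measure. There are $s,A>0$ and a sequence of $(s,A)$-Frostman measures $m_j\ll\sum_{g\in\Gamma}gm$ converging weakly to a measure with a non-zero absolutely continuous part.
\end{enumerate}
\end{prop}

Both rest on replacing a twist by its circle action, as in \cite{GX,CDM,BM}.

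\subsection{Invariant subspaces}
\begin{lem}\label{lem:hull}
Consider a $\Gamma$-invariant probability measure on the bundle of pairs $(x,E)$, where $E$ is a linear subspace of $\bigwedge^pT_xX$. Then almost every $E$ is invariant under $\Sp(T_xX)$. In particular, the projectivized tangent bundle carries no $\Gamma$-invariant probability measure.
\end{lem}
\begin{proof}
Fix $i$. By Poincar\'e recurrence, for almost every $(x,E)$ there are $k_j\to\infty$ with $\tau_i^{k_j}(x,E)\to(x,E)$. We may assume that $k_jh_i(x)\to t$ modulo $2\pi$, so that $\varphi_i^t(x)=x$. The map $U=\mathrm{Id}+N_{i,x}$ is unipotent, so $U^kE$ converges to a $U$-invariant subspace $E_\infty$. By \eqref{eq:twist-derivative}, $E=D_x\varphi_i^t(E_\infty)$. Since $D_x\varphi_i^t$ commutes with $U$, the subspace $E$ is $U$-invariant.

Thus $E$ is invariant under the Lie algebra generated by the maps $N_{i,x}$. A Lie algebra that acts irreducibly on a symplectic vector space and is generated by maps $v\mapsto\omega(\xi,v)\xi$ is the full symplectic Lie algebra \cite[Lemme~5.11]{Deligne}.
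\end{proof}

\subsection{Spectral gap}
Pseudodifferential operators were used to prove spectral gaps for random diffeomorphisms by DeWitt--Dolgopyat \cite{DD}. A soft form of that idea suffices here.

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
We first check that a finite-dimensional $\Gamma$-invariant subspace of $L^2(\nuG)$ consists of constants. For each $i$, it is spanned by eigenfunctions of $\tau_i$. On the $q$th Fourier mode of $\varphi_i$, the twist acts by multiplication by $e^{\sqrt{-1}qh_i}$. For $q\neq0$, the $q$th mode of an eigenfunction thus vanishes almost everywhere on $\{dh_i\neq0\}$. It also vanishes on $\{dh_i=0\}$, where the circle acts trivially. So the functions in our subspace are annihilated by every $\xi_i$, as distributions. They are constant because these fields span $TX$.

Now let $P_2$ be the Markov operator of the diagonal action on functions of mean zero in $L^2(X\times X)$. The left-hand side of the proposition equals $\langle P_2^k(f\otimes f),u\otimes u\rangle$, so it suffices to show that $P_2$ has spectral radius less than $1$. Otherwise there are unit vectors $F_j$ and a number $z$ with $|z|=1$ and $P_2F_j-zF_j\to0$. By uniform convexity, $F_j\circ g-zF_j\to0$ for each $g\in\supp\mu$.

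A weak limit of the $F_j$ is the kernel of a Hilbert--Schmidt operator $K$ such that $K^*K$ and $KK^*$ commute with $\Gamma$. By the first paragraph, this kernel is constant, hence zero. So $F_j\to0$ weakly. Along a subsequence, there is then a probability measure on the cosphere bundle of $X\times X$ such that $\langle AF_j,F_j\rangle$ tends to the integral of the principal symbol of $A$, for every classical pseudodifferential operator $A$ of order zero \cite{Gerard}. Conjugating $A$ by $g$ transports its symbol, so this measure is $\Gamma$-invariant.

One of the two components of the covector is non-zero on an invariant set of positive measure. Projecting to this component and identifying $T^*X$ with $TX$ by $\omega$, we contradict Lemma~\ref{lem:hull}.
\end{proof}

\subsection{Reaching an absolutely continuous measure}
Let $X_{\Q}$ be the set of points $x$ such that $h_i(x)\in\pi\Q$ whenever $\xi_i(x)\neq0$. It contains every finite orbit. It is countable, since each of its points is a regular preimage of a point of $(\pi\Q)^d$ under one of the countably many maps $(h_{i_1},\ldots,h_{i_d})$.

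Say that a set $\mathcal K$ of finite measures is \emph{saturated} if it has the following properties:
\begin{itemize}
\item if $m'\leq m\in\mathcal K$, then $m'\in\mathcal K$;
\item if $m\in\mathcal K$ has compact support in $\{\xi_i\neq0\}$ and $m(h_i\in\pi\Q)=0$, then the average of $m$ under $\varphi_i$ belongs to $\mathcal K$.
\end{itemize}

\begin{lem}\label{lem:saturated}
If a saturated set $\mathcal K$ contains a non-zero measure $m$ without atoms, then it contains a non-zero absolutely continuous measure.
\end{lem}
\begin{proof}
For $0\leq p\leq d$, we construct a map $\Phi_p(x,t)=\varphi_{i_p}^{t_p}\cdots\varphi_{i_1}^{t_1}(x)$ and a set $E_p\subset X\times(\R/2\pi\Z)^p$ of positive $m\otimes\mathrm{Haar}$ measure. We require that $\partial_t\Phi_p$ has rank $p$ on $E_p$, and that $\Phi_p$ sends the restriction of $m\otimes\mathrm{Haar}$ to $E_p$ into $\mathcal K$. Start with $E_0=X$.

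Let $p<d$. For $(x,t)\in E_p$, put $y=\Phi_p(x,t)$ and let $V$ be the image of $\partial_t\Phi_p$. For almost every $(x,t)$, there is $i$ with $\xi_i(y)\notin V$ and $h_i(y)\notin\pi\Q$. If $p=0$, this holds because $m(X_\Q)=0$. If $p>0$, irreducibility gives $i$ with $\xi_i(y)\notin V$ and $dh_i|_V\neq0$, and $h_i\circ\Phi_p$ avoids $\pi\Q$ at almost every point where its $t$-derivative is non-zero.

Choose $E'\subset E_p$ of positive measure on which a single $i$ works and $|\xi_i(y)|$ is bounded below. Then $i_{p+1}=i$ and $E_{p+1}=E'\times\R/2\pi\Z$ have the required properties. For $p=d$, the image measure is absolutely continuous by the inverse function theorem and Fubini's theorem.
\end{proof}

Write $S_q=\frac1q\sum_{k=1}^q(\tau_i^k)_*$. If $m(h_i\in\pi\Q)=0$, then $S_qm$ converges to the $\varphi_i$-average of $m$, by equidistribution of irrational rotations.

\begin{lem}\label{lem:uniform-frostman}
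Let $K\subset\{\xi_i\neq0\}$ be compact, and let $s\in(0,1)$ and $A>0$. There is $A'$ such that $S_qm$ is $(s/4,A')$-Frostman for all $q$ and all $(s,A)$-Frostman measures $m$ supported in $K$.
\end{lem}
\begin{proof}
We drop the index $i$. We may use a $\varphi$-invariant metric and assume that $K$ is $\varphi$-invariant. Let $r$ be small, let $x,y\in K$ satisfy $\dist(x,y)\geq\sqrt r$, and put $a=h(y)-h(x)$. Then $\dist(\tau^kx,\tau^ky)\leq2r$ exactly when $ka$ belongs to
\[
\Sigma=\{t\in\R:\dist(x,\varphi^ty)\leq2r\}.
\]
If $\Sigma\neq\emptyset$, then $|a|\leq Cr$. The set $\Sigma$ misses $(-\sqrt r/C,\sqrt r/C)$. Since $\xi$ does not vanish on $K$, it meets every interval of length $1/C$ in a set of diameter at most $Cr$. So the number of $k\in[1,q]$ with $ka\in\Sigma$ is zero if $q|a|<\sqrt r/C$, and otherwise it is at most
\[
(1+Cq|a|)\cdot 2Cr/|a|\leq C'q\sqrt r.
\]
For a ball $B$ of radius $r$, we deduce $S_qm(B)^2\leq\frac1q\sum_km(\tau^{-k}B)^2\leq Ar^{s/2}+C'\sqrt r$.
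\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spread}]
If $\nu$ is invariant, then $m\leq\nu$ implies $S_qm\leq\nu$, so the measures dominated by $\nu$ form a saturated set. If $\nu$ has no atoms, it is not singular to $\nuG$ by Lemma~\ref{lem:saturated}. This proves (1).

For (2), let $\mathcal K$ consist of the measures dominated by the weak limit of some sequence $m_j\ll\sum_g gm$ with common Frostman constants. It contains $m$, and we check that it is saturated. Let $m'\leq m_\infty=\lim m_j$ be as in the second saturation condition. After multiplying by a continuous cutoff, we may assume that the $m_j$ are supported in a fixed compact subset of $\{\xi_i\neq0\}$. Any limit point of $S_qm_\infty$ dominates the $\varphi_i$-average of $m'$. It is also the limit of a diagonal sequence of measures $S_qm_j$, and these have common Frostman constants by Lemma~\ref{lem:uniform-frostman}. Lemma~\ref{lem:saturated} now gives (2).
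\end{proof}

\begin{rmk}
Part (1) recovers the main theorem of \cite{BM}. We average along one twist at a time because, for $n\geq5$, the resonant values of the moment map of a pants decomposition fill countably many hyperplanes. They are not a countable set, as is used in \cite[Section~5.3]{BM}.
\end{rmk}

\section{Regular points}\label{sec:regular}
\subsection{Overview}
Let $\lambda_1\geq\cdots\geq\lambda_d=-\lambda_1$ be the Lyapunov exponents of $D_xw_k$ for $\nuG$, and put $\Lambda_p=\lambda_1+\cdots+\lambda_p$. We will see that $0<\lambda_1\leq L$. For a linear map $A$, let $\sigma_1(A)\geq\cdots\geq\sigma_d(A)$ be its singular values. Let $V_p(A)$ be the span, in the source, of the first $p$ singular vectors.

\begin{defn}
Let $T$ be a positive integer. A random linear map $A$ is \emph{$(T,\kappa,\eps)$-good} if $|\log\sigma_i(A)-\lambda_iT|\leq\eps T$ always holds for all $i$, and
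\[
\PP\big(|\langle V_p(A),W\rangle|\leq r\big)\leq e^{\eps T}r^\kappa
\]
whenever $\lambda_p>\lambda_{p+1}$, $W$ is a $p$-plane and $r\in[e^{-2LT},1]$.

The set $R_T(\kappa,\eps,\eta)$ of \emph{regular points} consists of those $x$ for which $D_xw_T$ is $(T,\kappa,\eps)$-good after conditioning $(g_1,\ldots,g_T)$ on some event of probability at least $1-e^{-\eta T}$.
\end{defn}

A set $\mathcal M$ of measures of mass at most $1$ is \emph{typical} if, for every continuous $\psi$ and every $\eps>0$, there are $C,\eta>0$ such that
\begin{equation}\label{eq:typical}
\PP_m\Big(\Big|\frac1k\sum_{i<k}\psi(x_i)-\int\psi\,d\nuG\Big|>\eps\Big)\leq Ce^{-\eta k}\qquad(m\in\mathcal M,\ k\geq1).
\end{equation}
The set $\{\nuG\}$ is typical. Indeed, by Proposition~\ref{prop:gap} and perturbation of a simple isolated eigenvalue, the operator $e^{t\psi}P$ on $L^2(\nuG)$ has spectral radius $1+t\int\psi\,d\nuG+O(t^2)$. The exponential Markov inequality then gives \eqref{eq:typical}.

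\begin{prop}\label{prop:regular}
If $\mathcal M$ is typical, there is $\kappa\in(0,1)$ with the following property. For every $\eps>0$ there is $\eta>0$ such that, for all large $T$ and all $m\in\mathcal M$, the complement of $R_T(\kappa,\eps,\eta)$ lies in a set of $m$-measure at most $e^{-\eta T}$.
\end{prop}

\subsection{Growth of subspaces}
For a $p$-plane $W\subset T_xX$, let $\Jac_k(x,W)$ be the Jacobian of $D_xw_k$ on $W$. Put $F_p=\E\log\Jac_1$, a continuous function on the Grassmann bundle $\Gr_p(TX)$. The next lemma follows the argument of Furstenberg--Kifer \cite{FK}.

\begin{lem}\label{lem:FK}
Let $m$ be an ergodic $\Gamma$-invariant probability measure. Its top Lyapunov exponent is positive. If $1\leq p<d$ and $\hat m$ is a stationary measure on $\Gr_p(TX)$ projecting to $m$, then $\int F_p\,d\hat m$ is the sum $\Lambda_p(m)$ of the top $p$ exponents of $m$.
\end{lem}
\begin{proof}
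The exponents add up to zero. They are not all equal, by Fact~\ref{fact:invariance} and Lemma~\ref{lem:hull}.

For the second assertion, we may assume that $\hat m$ is ergodic. Put $\Lambda=\int F_p\,d\hat m$. For $\hat m$-almost every $(x,W)$, Birkhoff's theorem gives $\frac1k\log\Jac_k(x,W)\to\Lambda$ almost surely. In particular, $\Lambda\leq\Lambda_p(m)$.

Let $E(x)\subset\bigwedge^pT_xX$ be the subspace of vectors whose exponential growth rate is almost surely at most $\Lambda$. We have $D_xg(E(x))\subset E(gx)$ for $g\in\supp\mu$, hence for $g\in\Gamma$, and equality holds because $\Gamma$ is a group. By Lemma~\ref{lem:hull}, $E(x)$ is almost everywhere $\Sp(T_xX)$-invariant. So it contains the $p$-vectors of all symplectic translates of some plane $W$.

Fix such an $x$ and a typical $\mathbf g$. All vectors of $E(x)$ grow at rate at most $\Lambda$. Oseledets' theorem gives a $(d-p)$-plane $W'$ such that every $p$-plane transverse to $W'$ grows at rate $\Lambda_p(m)$. The symplectic group is transitive on lines, so the pairs $(a,[v])\in\Sp(T_xX)\times\mathbf P(W)$ with $av\in W'$ form a manifold of dimension $\dim\Sp(T_xX)-1$. Hence some translate $aW$ is transverse to $W'$, and $\Lambda\geq\Lambda_p(m)$.
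\end{proof}

\subsection{Large deviations}
Let $\mathcal M$ be typical, and define
\[
\Delta_k(x,\eps)=\sup_{p,W}\PP\big(|\log\Jac_k(x,W)-k\Lambda_p|>\eps k\big).
\]

\begin{claim}\label{claim:LD}
For every $\eps>0$, the integral $\int\Delta_k(x,\eps)\,dm(x)$ decays exponentially in $k$, uniformly for $m\in\mathcal M$.
\end{claim}
\begin{proof}
Put $F_{p,q}=\frac1q\E\log\Jac_q=\frac1q\sum_{i<q}P^iF_p$, and consider the continuous function
\[
\psi_q(x)=\max_{p,W}|F_{p,q}(x,W)-\Lambda_p|.
\]
We first show that $\int\psi_q\,d\nuG\to0$. On one hand, $F_{p,q}(x,W)\leq\frac1q\E\log\|\bigwedge^pD_xw_q\|$, which tends to $\Lambda_p$ in $L^1(\nuG)$ by the subadditive ergodic theorem. On the other hand, lift $\nuG$ to $\Gr_p(TX)$ by a measurable choice of $W$ minimizing $F_{p,q}(x,W)$, and average this lift over the first $q$ steps of the walk. As $q\to\infty$, the limit points are stationary and project to $\nuG$. Lemma~\ref{lem:FK} gives $\int\min_WF_{p,q}\,d\nuG\to\Lambda_p$. The two estimates together prove the assertion.

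Fix $q$ with $\int\psi_q\,d\nuG<\eps/4$. We have $F_p-F_{p,q}=v-Pv$ for a continuous function $v$. So $\log\Jac_k(x,W)$ differs from $\sum_{i<k}F_{p,q}(w_i(x,W))$ by a bounded term and a martingale with bounded increments. The latter sum is within $\sum_{i<k}\psi_q(x_i)$ of $k\Lambda_p$. We conclude by Azuma's inequality and \eqref{eq:typical}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:regular}]
Write $A_k=D_xw_k$. The norm $\|\bigwedge^pA_k\|=\sigma_1\cdots\sigma_p$ is comparable to the largest Jacobian of a coordinate $p$-plane. So for large $k$, outside an event of probability at most $2^d\Delta_k(x,\eps')$,
\begin{equation}\label{eq:singular}
\big|\log\|{\textstyle\bigwedge^p}A_k\|-k\Lambda_p\big|\leq2\eps'k\quad\text{and}\quad|\log\sigma_p(A_k)-k\lambda_p|\leq4\eps'k\quad\text{for all }p.
\end{equation}
Take $k=T$ and $\eps'=\eps/4$. By Claim~\ref{claim:LD} and Markov's inequality, for $x$ outside an exponentially small set, the condition on singular values fails with exponentially small probability. We will condition on the event that it holds.

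Let $\chi\leq2L$ be the smallest non-zero difference $\lambda_p-\lambda_{p+1}$. By Claim~\ref{claim:LD}, there is $\eta_0\in(0,1/2)$, independent of $\eps$, such that all $x$ outside a set exponentially small in $T$ satisfy
\[
\Delta_k(x,\chi/100)\leq e^{-\eta_0k}\quad\text{for all }k\geq\eps T/L.
\]
Fix such an $x$, an index $p$ with $\lambda_p>\lambda_{p+1}$, a $p$-plane $W$, and $k\in[\eps T/L,T]$. By \eqref{eq:singular}, outside an event of probability $Ce^{-\eta_0k}$, we have
\[
\Jac_k(x,W)\geq e^{-\chi k/8}\|{\textstyle\bigwedge^p}A_k\|\qquad\text{and}\qquad\frac{\sigma_{p+1}(A_i)}{\sigma_p(A_i)}\leq e^{-\chi i/2}\quad\text{for all }i\geq k.
\]
The last ratio is that of the two largest singular values of $\bigwedge^pA_i$. Consequently $|\langle V_p(A_k),W\rangle|\geq e^{-\chi k/8}-e^{-\chi k/2}$. Moreover, a unit $p$-vector $z$ orthogonal to that of $V_p(A_i)$ satisfies
\[
|\langle z,V_p(A_{i+1})\rangle|\leq\frac{\|\bigwedge^pA_{i+1}z\|}{\|\bigwedge^pA_{i+1}\|}\leq C\frac{\|\bigwedge^pA_iz\|}{\|\bigwedge^pA_i\|}\leq Ce^{-\chi i/2}.
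\]
So $V_p(A_T)$ is within $Ce^{-\chi k/2}$ of $V_p(A_k)$, and $|\langle V_p(A_T),W\rangle|>e^{-\chi k/4}\geq e^{-2Lk}$.

With $\kappa=\eta_0/2L$, we have shown that $\PP(|\langle V_p(A_T),W\rangle|\leq r)\leq Cr^\kappa$ for $r\in[e^{-2LT},e^{-2\eps T}]$. For larger $r$, we have $e^{\eps T/2}r^\kappa\geq1$. Conditioning costs at most a factor $2$, so $x$ is regular when $\eta$ is small and $T$ is large.
\end{proof}

\section{Equidistribution along regular trajectories}\label{sec:increase}
\subsection{Overview}
We now show that the part of a Frostman measure that keeps visiting regular points equidistributes. Given $\kappa,\eps,\eta$ and integers $1\leq J<M$, let $U_T$ be the open $e^{-5LT}$-neighborhood of $R_T=R_T(\kappa,\eps,\eta)$, and define the open event
\[
G_T=\{(x,\mathbf g):x_{jT}\in U_T\text{ for all }J\leq j<M\}.
\]

\begin{prop}\label{prop:engine}
Given $s,\kappa\in(0,1)$, there are $\eps,c,c'\in(0,1/2)$ with the following property. For every $J\geq1$, every sufficiently large $M$ and every $\eta>0$, there is $\eta'>0$ such that the following holds for all large $T$. Put $N=MT$, and let $\nu$ be $(s,e^{cN})$-Frostman. Then there is a random measure $\nu'\leq\nu$, depending on $g_1,\ldots,g_N$, such that
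\begin{enumerate}
\item $\E\,(\nu-\nu')\{x:(x,\mathbf g)\in G_T\}\leq e^{-\eta'T}$;
\item for every Lipschitz function $f$ and every integer $k\in[(1+c)N,(1+2c)N]$,
\[
\E\Big|\int f(x_k)\,d\nu'(x)-|\nu'|\int f\,d\nuG\Big|\leq e^{-c'N}\|f\|_{\Lip}.
\]
\end{enumerate}
\end{prop}

It is essential for Section~\ref{sec:stationary} that $c'$ does not depend on $J$ or $M$. We use the following form of Theorem~\ref{thm:BH}, derived in Appendix~\ref{apx}.

\begin{lem}\label{lem:linear}
Given $\kappa,\theta\in(0,1)$, there is $\eps\in(0,1/2)$ such that the following holds for large $T$. Let $A$ be a $(T,\kappa,\eps)$-good linear map on $\R^d$ taking finitely many values. Let $K,r_0>0$ and $\beta\in[\theta,d-\theta]$, and let $m$ be a finite measure with
\[
m(B(x,r_0e^u))\leq Ke^{\beta u}\qquad(x\in\R^d,\ |u|\leq LT).
\]
Then there are measures $m_A\leq m$ such that $\E|m-m_A|\leq e^{-\eps T}|m|$ and
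\[
m_A\big(x+A^{-1}B(0,10r_0)\big)\leq Ke^{-\eps T}\qquad(x\in\R^d).
\]
\end{lem}

\subsection{Increasing the dimension}
Put $\theta=\min(s,\gamma/16L)$, with $\gamma$ from Proposition~\ref{prop:gap}. Take $\eps$ from Lemma~\ref{lem:linear}, and set
\[
c=\frac{\eps}{64dL},\qquad c'=\frac{\gamma c}5,\qquad D=4LcN=\frac{\eps N}{16d}.
\]
Let $H$ be the concave function with $H(0)=0$ whose derivative equals $d-\theta$ on $[0,D]$, equals $s$ on $[2D,\infty)$, and is affine in between. It satisfies $|H''|\leq d/D$ and $H(t)\leq\min(dt,st+2dD)$. We take $M\geq2J$ so large that
\begin{equation}\label{eq:M-large}
LJT\leq D,\qquad dL^2T^2/D\leq\eps T/8,\qquad 7dLT\leq\theta D.
\end{equation}
For $J\leq j\leq M$, put
\[
t_j=D+2(M-j)LT,\qquad a_j=\max\big(4dD-(j-J)\eps T/2,\ 7dLT\big).
\]

\begin{claim}\label{claim:increase}
There are measures $\nu=\nu_J\geq\cdots\geq\nu_M$, with $\nu_j$ depending on $g_1,\ldots,g_{jT}$, such that $m_j=w_{jT}\nu_j$ satisfies
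\begin{equation}\label{eq:barrier}
m_j(B(y,e^{-t}))\leq e^{a_j-H(t)}\qquad(y\in X,\ 0\leq t\leq t_j).
\end{equation}
Moreover, the mass of $\nu_j-\nu_{j+1}$ on $\{x_{jT}\in U_T\}$ has expectation at most $e^{-\eta T}+t_Je^{-\eps T}$.
\end{claim}
\begin{proof}
For $j=J$, the left-hand side of \eqref{eq:barrier} is at most $e^{cN+LJT-st}\leq e^{4dD-H(t)}$.

Suppose that $\nu_j$ is constructed, and condition on $g_1,\ldots,g_{jT}$. Let $w$ be the product of the next $T$ steps. Discard the part of $m_j$ outside $U_T$. Choose a maximal $e^{-5LT}$-separated set of points $z\in R_T$, and partition $U_T$ into Borel cells $E_z\subset B(z,2e^{-5LT})$.

In exponential charts at $z$ and $wz$, the second derivative of $w$ on this ball is $O(e^{2LT})$. So its derivative differs from $A=D_zw$ by $O(e^{-3LT})$, whereas $\sigma_d(A)\geq e^{-LT}$. For large $T$, it follows that
\begin{equation}\label{eq:linearize}
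\dist(wx,wx')\geq\tfrac12|A(x-x')|\qquad(x,x'\in E_z).
\end{equation}

Let $t$ be an integer in $[6LT,t_{j+1}]$. By \eqref{eq:M-large}, we have $H(t-u)\geq H(t)-H'(t)u-\eps T/8$ for $|u|\leq LT$. So \eqref{eq:barrier} allows us to apply Lemma~\ref{lem:linear} to $m_j|_{E_z}$, read in the chart, with
\[
r_0=e^{-t},\qquad\beta=H'(t),\qquad K=e^{a_j-H(t)+\eps T/4}.
\]
On the event that makes $z$ regular, keep the infimum over $t$ of the resulting measures. Off this event, discard the cell. Let $m_{j+1}$ be the image under $w$ of everything kept. This defines $\nu_{j+1}$, and the loss of mass is as announced.

For an integer $t$ as above, the set $w^{-1}B(y,e^{-t})$ has diameter at most $2e^{-5LT}$, so it meets a bounded number of cells. By \eqref{eq:linearize}, its intersection with each lies in a translate of $A^{-1}B(0,10e^{-t})$. Therefore
\[
m_{j+1}(B(y,e^{-t}))\leq CKe^{-\eps T}\leq e^{-d}e^{a_{j+1}-H(t)}.
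\]
Rounding down gives \eqref{eq:barrier} for real $t\geq7LT$. For $t\leq7LT$, its right-hand side is at least $1$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Proposition~\ref{prop:engine}]
Take $\nu'=\nu_M$. Summing the losses in Claim~\ref{claim:increase} gives (1).

Since $(M-J)\eps T/2\geq4dD$, we have $a_M=7dLT\leq\theta D$. So $m_M$ gives mass at most $e^{-(d-2\theta)D}$ to balls of radius $e^{-D}$. The density $u$ of its $e^{-D}$-smoothing therefore satisfies
\[
\|u\|_2^2\leq Ce^{2\theta D}\leq Ce^{\gamma cN/2}.
\]
The remaining $k-N\in[cN,2cN]$ steps are independent of $u$. Their product is $e^{D/2}$-Lipschitz, so smoothing changes the integral in (2) by at most $e^{-D/2}\Lip(f)$. After smoothing, Proposition~\ref{prop:gap} bounds the expectation by $Ce^{-\gamma cN/4}\sup|f|$. This proves (2).
\end{proof}

\section{Stationary measures}\label{sec:stationary}
\subsection{Overview}
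So far, the only measure known to be typical is $\nuG$. We now show that this is enough.

\begin{prop}\label{prop:stationary}
Every ergodic stationary measure $\nu$ on $X$ is either $\nuG$ or uniform on a finite orbit.
\end{prop}

If $\nu$ has atoms, those of maximal mass form a finite invariant set, and we are done. If $\nu$ is invariant and has no atoms, we apply Proposition~\ref{prop:spread}(1). In the rest of the section we assume that $\nu$ is not invariant, and we reach a contradiction by proving $\nu\ll\nuG$.

\subsection{Positive dimension}
The next claim is a direct form of the classical relation between Furstenberg entropy and dimension.

\begin{claim}\label{claim:positive}
The measure $\nu$ dominates a non-zero Frostman measure.
\end{claim}
\begin{proof}
Choose a Lipschitz function $f$ with $\int f\,d\nu=0$ such that the numbers $f_g=\int f\,d(g\nu)$, $g\in\supp\mu$, are not all zero. Stationarity gives $\sum_g\mu(g)f_g=0$. For a small $t>0$, put
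\[
Z_k(\mathbf g,y)=\prod_{i=1}^k\Big(1+tf_{g_i}f(g_{i-1}^{-1}\cdots g_1^{-1}y)\Big).
\]
Then $\E Z_k(\cdot,y)=1$ for every $y$, and $Z_k(\mathbf g,y)\leq CZ_k(\mathbf g,y')$ when $\dist(y,y')\leq e^{-2Lk}$.

Let $\Pi$ be the probability measure on pairs $(\mathbf g,y)$ under which $\mathbf g$ has law $\PP$ and, given $g_1,\ldots,g_k$, the point $y$ has law $g_1\cdots g_k\nu$. These conditions are consistent by stationarity. The measure $\Pi$ is invariant under $(\mathbf g,y)\mapsto((g_2,g_3,\ldots),g_1^{-1}y)$, and $\log Z_k$ is a Birkhoff sum for this map. Moreover,
\[
\int\log Z_1\,d\Pi=t\sum_g\mu(g)f_g^2+O(t^2)>0.
\]
So there are $a>0$ and a set $E$ with $\Pi(E)>0$ on which $Z_k\geq e^{ak}/C$ for all $k$. For every $y'$, Markov's inequality gives
\[
\Pi\big(E\cap\{y\in B(y',e^{-2Lk})\}\big)\leq\PP\big(Z_k(\cdot,y')\geq e^{ak}/C\big)\leq Ce^{-ak}.
\]
The projection of $\Pi|_E$ to $X$ is the required measure.
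\end{proof}

Stationarity also gives $g\nu\ll\nu$ for all $g\in\Gamma$. So Proposition~\ref{prop:spread}(2) provides $s\in(0,1)$, $A>0$ and $(s,A)$-Frostman measures $m_j\ll\nu$ whose weak limit dominates a non-zero measure $m_*\leq\nuG$.

\subsection{Regularity sustains itself}
We fix parameters in the following order. Take $\kappa$ from Proposition~\ref{prop:regular} for $\mathcal M=\{\nuG\}$, then $\eps,c,c'$ from Proposition~\ref{prop:engine}, then $\eta$ from Proposition~\ref{prop:regular}. Put $J=\lceil12L/c'\rceil$, and take $M$ and $\eta'$ from Proposition~\ref{prop:engine}.

Let $T(k)=\lfloor k/((1+c)M)\rfloor$. For large $k$, Proposition~\ref{prop:engine} applies at time $k$ with $T=T(k)$, and $MT(k)\geq k/2$. For every $(s,A)$-Frostman measure $m$ and every Lipschitz function $f\colon X\to[0,1]$, we obtain
\begin{equation}\label{eq:domination}
\int_{G_{T(k)}}f(x_k)\,d\PP_m\leq\int f\,d\nuG+e^{-\eta'T(k)}+e^{-c'k/2}\|f\|_{\Lip}.
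\end{equation}

\begin{claim}\label{claim:first-failure}
For all large $T$ and every $(s,A)$-Frostman measure $m$,
\[
\PP_m\Big(\Big(\bigcap_{T/2M\leq T'<T}G_{T'}\Big)\setminus G_T\Big)\leq p_T:=M\big(e^{-\eta T}+e^{-\eta'T/2M}+2e^{-LT}\big).
\]
\end{claim}
\begin{proof}
Let $f=\min(1,e^{5LT}\dist(\cdot,R_T))$. This function equals $1$ outside $U_T$, and it satisfies $\int f\,d\nuG\leq e^{-\eta T}$ and $\|f\|_{\Lip}\leq2e^{5LT}$. For $k=jT$ with $J\leq j<M$, we have $T/2M\leq T(k)<T$ and $c'k/2\geq6LT$. Now sum \eqref{eq:domination} over these values of $k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stationary}]
Choose a large $T_0$ with $\sum_{T\geq T_0}p_T<|m_*|/4$, and put
\[
G'=\bigcap_{T_0\leq T<2MT_0}G_T,\qquad G=\bigcap_{T\geq T_0}G_T.
\]
Since $m_*\leq\nuG$ and $\nuG$ is invariant, the complement of $G_T$ has $\PP_{m_*}$-measure at most $Me^{-\eta T}\leq p_T$. Thus $\PP_{m_*}(G')\geq3|m_*|/4$. The event $G'$ is open, so $\PP_m(G')>|m_*|/2$ for some $m=m_j$. Considering the first $T$ at which $G_T$ fails, we deduce from Claim~\ref{claim:first-failure} that $\PP_m(G)\geq|m_*|/4$.

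We have $\PP_m\ll\PP_\nu$ and $\nu$ is ergodic. So the time averages of $f(x_k)$ converge to $\int f\,d\nu$ almost everywhere for $\PP_m$. Averaging \eqref{eq:domination} over $k$ gives
\[
\PP_m(G)\int f\,d\nu\leq\int f\,d\nuG
\]
for every Lipschitz $f\colon X\to[0,1]$. Hence $\nu\ll\nuG$. Both measures are ergodic, so $\nu=\nuG$, contrary to our assumption.
\end{proof}

\section{Proof of the main results}\label{sec:proof}
\subsection{Overview}
Proposition~\ref{prop:stationary} implies that nearby points repel each other (Section~\ref{sec:repulsion}). We deduce that measures of finite energy form a typical set (Section~\ref{sec:energy}), so that the event $G_T$ has probability exponentially close to $1$ for them. Theorem~\ref{thm:C} follows. Together with Proposition~\ref{prop:irreducible}, it gives Theorem~\ref{thm:A} and Corollary~\ref{cor:B}.

\subsection{Repulsion from the diagonal}\label{sec:repulsion}
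The arguments of this subsection are standard; compare \cite{BQ,CD}. Every ergodic stationary measure on $X$ is now known to be invariant. By Lemma~\ref{lem:FK}, $F_1$ has positive integral for every stationary measure on $\Gr_1(TX)$. Hence there is $q$ such that $\E\log|D_xw_q(v)|\geq2$ for all unit vectors $v$. Otherwise, averaging the walks started at bad vectors would give a stationary measure with $\int F_1\leq0$.

By Taylor's formula, there is $u_*>0$ such that
\begin{equation}\label{eq:drift}
\E\log\dist(x_q,y_q)\geq\log\dist(x,y)+1\qquad\text{if }0<\dist(x,y)\leq e^{-u_*}.
\end{equation}
The logarithm of the distance changes by at most $Lq$ in $q$ steps. So for a small $s\in(0,1)$, which we now fix, $\E\dist(x_q,y_q)^{-s}\leq e^{-s/2}\dist(x,y)^{-s}+C$. Iterating gives
\begin{equation}\label{eq:margulis}
\E\dist(x_k,y_k)^{-s}\leq C\big(1+e^{-sk/2q}\dist(x,y)^{-s}\big).
\end{equation}

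\begin{claim}\label{claim:diagonal}
For every $a>0$, there are $r,\eta>0$ such that, if $k$ is large and $\dist(x,y)\geq e^{-\eta k}$, then
\[
\PP\big(\#\{i<k:\dist(x_i,y_i)<r\}\geq ak\big)\leq e^{-\eta k}.
\]
\end{claim}
\begin{proof}
Put $u_i=-\log\dist(x_{qi},y_{qi})$ and $l=\lceil k/q\rceil$. For a large $K$, let $\Psi$ vanish on $(-\infty,u_*]$ and satisfy $\Psi'(u)=\min(1,(u-u_*)/K)$ beyond. By \eqref{eq:drift}, the conditional expectation of $\Psi(u_{i+1})-\Psi(u_i)$ is at most $-\Psi'(u_i)+(Lq)^2/K$. Since $\Psi\geq0$ and $\Psi(u_0)\leq\eta k$, the number of $i<l$ with $u_i\geq u_*+K$ is at most $\eta k+l(Lq)^2/K$ plus a martingale with bounded increments. Take $K$ large, $\eta$ small and $r=e^{-u_*-K-Lq}$, and apply Azuma's inequality.
\end{proof}

\subsection{Measures of finite energy}\label{sec:energy}
The \emph{energy} of a probability measure $m$ is
\[
I(m)=\iint\dist(x,y)^{-s}\,dm(x)\,dm(y)\geq1.
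\]

\begin{lem}\label{lem:energy}
The measures $m/I(m)$, where $m$ ranges over the probability measures of finite energy, form a typical set.
\end{lem}
\begin{proof}
Suppose not. After changing the sign of $\psi$ if necessary, we find $\psi$, $\eps$, a sequence of times $k\to\infty$ and measures $m=m_k$ with $I(m)=e^{o(k)}$, such that the event
\[
E=\Big\{\frac1k\sum_{i<k}\psi(x_i)>\int\psi\,d\nuG+\eps\Big\}
\]
has probability $p=\PP_m(E)=e^{-o(k)}$. Let $E_{\mathbf g}\subset X$ be its slices. Remove those with $m(E_{\mathbf g})<p/2$, which leaves probability at least $p/2$.

Choose $\mathbf g$ with density proportional to $m(E_{\mathbf g})$. Then choose $x$ and $y$ independently, according to $m$ conditioned on $E_{\mathbf g}$. The law of $(x,y,\mathbf g)$ has density at most $4/p^2=e^{o(k)}$ with respect to $m\otimes m\otimes\PP$. So events that were exponentially unlikely still have probability tending to zero.

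Let $\bar m$ be a limit point of the average, over $i<k$, of the new laws of $x_i$. Then $\int\psi\,d\bar m\geq\int\psi\,d\nuG+\eps$. Azuma's inequality, applied to the martingales $\sum_i(f(x_{i+1})-Pf(x_i))$ with $f$ continuous, shows that $\bar m$ is stationary.

Suppose that $\bar m$ has an atom of mass $a>0$. Given $\mathbf g$, the points $x_i$ and $y_i$ are independent and have the same law. By Jensen's inequality, for every $r>0$, the expected proportion of times $i<k$ with $\dist(x_i,y_i)<r$ is at least $a^2-o(1)$. On the other hand, the pairs with $\dist(x,y)<e^{-\eta k}$ have $m\otimes m$-measure at most $I(m)e^{-s\eta k}$. So Claim~\ref{claim:diagonal}, applied to $a^2/2$, gives a contradiction.

Hence $\bar m$ has no atoms, and it gives no mass to the countable set $X_\Q$, which contains the finite orbits. Proposition~\ref{prop:stationary} and ergodic decomposition yield $\bar m=\nuG$. This contradicts the inequality for $\psi$.
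\end{proof}

\subsection{The main inequality}
Take $\kappa$ from Proposition~\ref{prop:regular} for the typical set of Lemma~\ref{lem:energy}. Apply Proposition~\ref{prop:engine} with exponent $s/2$ and $J=1$, taking $\eta$ from Proposition~\ref{prop:regular}. This fixes $\eps,c,c',M$ and $\eta'$. Put $k_T=\lceil(1+c)MT\rceil$.

\begin{claim}\label{claim:finite-energy}
There is $\zeta_0>0$ such that, for large $T$, every probability measure $\nu$ with $I(\nu)\leq e^{\zeta_0T}$ satisfies $\E\,\W(w_{k_T}\nu,\nuG)\leq e^{-\zeta_0T}$.
\end{claim}
\begin{proof}
Assume that $\zeta_0\leq\min(c,\eta/2)$. Since $\nu(B(x,r))^2\leq(2r)^sI(\nu)$, the measure $\nu$ is $(s/2,e^{cMT})$-Frostman. Apply Proposition~\ref{prop:regular} to the measures $w_{jT}\nu/I(w_{jT}\nu)$. With \eqref{eq:margulis}, this gives
\[
1-\PP_\nu(G_T)\leq\sum_{j<M}\E\,I(w_{jT}\nu)\,e^{-\eta T}\leq Ce^{-\eta T/2}.
\]
So the measure $\nu'$ of Proposition~\ref{prop:engine} satisfies $\E|\nu-\nu'|\leq e^{-\eta'T}+Ce^{-\eta T/2}$. For some $\zeta_1>0$ independent of $\zeta_0$, we obtain
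\[
\E\Big|\int f\,d(w_{k_T}\nu)-\int f\,d\nuG\Big|\leq e^{-\zeta_1T}\|f\|_{\Lip}
\]
for every Lipschitz $f$. It remains to use \eqref{eq:partition} with $\delta=e^{-\zeta_1T/(d+2)}$ and to take $\zeta_0<\zeta_1/(d+2)$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:main}]
Put $a=\sup_x\nu(B(x,r))$, so that $a\geq r^d/C$. We may assume that $a$ is small. Let $T=\lfloor\log(1/a)/4LM\rfloor$. Then
\[
k_T\leq2MT\leq\frac{\log(1/a)}{2L}\leq C\log(1/r).
\]
If the constant in the theorem is large enough, then $k_0=k-k_T$ is at least $2q\log(1/r)$.

Let $\tilde\nu$ be the $a$-smoothing of $w_{k_0}\nu$. Since $s<d$,
\[
\E\,I(\tilde\nu)\leq C\,\E\iint\max\big(\dist(x_{k_0},y_{k_0}),a\big)^{-s}\,d\nu(x)\,d\nu(y)\leq C.
\]
Indeed, the pairs with $\dist(x,y)<r$ contribute at most $a^{1-s}$, and \eqref{eq:margulis} bounds the others. So $I(\tilde\nu)\leq e^{\zeta_0T}$ outside an event of probability $Ce^{-\zeta_0T}$.

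The product of the last $k_T$ steps is independent of $\tilde\nu$ and is $a^{-1/2}$-Lipschitz. Claim~\ref{claim:finite-energy} therefore gives $\E\,\W(w_k\nu,\nuG)\leq a^{1/2}+Ce^{-\zeta_0T}$. This is \eqref{eq:main} with $\zeta=\min(1/2,\zeta_0/4LM)$.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:B}}
By convexity, \eqref{eq:main} also bounds $\W(\mu^{*k}*\nu,\nuG)$.

(1) Apply \eqref{eq:main} with $r=e^{-k/C}$, followed by Markov's inequality and the Borel--Cantelli lemma.

(2) Let $\nu$ be a Frostman probability measure, and let $\eta>0$ be small in terms of its exponent. For large $k$, apply \eqref{eq:main} with $r=e^{-k/C}$ to $\nu$ conditioned on any set of measure at least $e^{-\eta k}$. The mean of $P^kf-\int f\,d\nuG$ over that set is at most $e^{-\eta k}\Lip(f)$ in absolute value. Treating the two signs separately, we get
\[
\nu\Big(\Big|P^kf-\int f\,d\nuG\Big|>e^{-\eta k}\Lip(f)\Big)\leq2e^{-\eta k}.
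\]
Use \eqref{eq:partition} with $\delta=e^{-\eta k/(d+2)}$. It gives $\W(\mu^{*k}*\delta_x,\nuG)\leq C\delta$ outside a set of $\nu$-measure $C\delta^2$. By Borel--Cantelli, the Borel set of points where convergence is not exponential is null for every Frostman measure. By Frostman's lemma, it has Hausdorff dimension zero.

(3) Apply \eqref{eq:main} to the uniform measure $\nu$ on $Z$, with $r$ small. Some $g\in\Gamma$ satisfies $\W(g\nu,\nuG)\leq C|Z|^{-\zeta}$. If $gZ$ misses a ball of radius $\delta$, then this distance is at least $\delta^{d+1}/C$.

(4) The second assertion is Proposition~\ref{prop:stationary}. For the first, \eqref{eq:main} reduces us to showing that the largest atom of $p_k=\mu^{*k}*\delta_x$ tends to zero. Choose $l\geq1$ such that $\supp\mu^{*l}$ contains the identity. This support generates a subgroup $\Gamma'$ of finite index in $\Gamma$. In $\ell^2(\Gamma x)$, we have
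\[
\int\|gp_k-p_{k+l}\|^2\,d\mu^{*l}(g)=\|p_k\|^2-\|p_{k+l}\|^2\longrightarrow0.
\]
So $\|gp_k-p_k\|_\infty\to0$ for all $g\in\supp\mu^{*l}$.

Suppose that $\max p_k\geq a>0$ for infinitely many $k$. At most $2/a$ atoms of $p_k$ exceed $a/2$, so the values of $p_k$ avoid a subinterval of $(a/2,a)$ of length $a^2/8$. For large such $k$, the atoms above this subinterval form a non-empty finite $\Gamma'$-invariant subset of $\Gamma x$. Then $\Gamma x$ is finite, a contradiction.\qed

\appendix
\section{Multislicing at an arbitrary scale}\label{apx}
We prove Lemma~\ref{lem:linear}. Beyond a change of scale, the point is to make the discarded mass proportional to $|m|$.

We may assume that $r_0=1$. Put $R=e^{\lambda_1T}$, $\delta=R^{-2}$ and $r_i=(\lambda_1+\lambda_i)/2\lambda_1$. Take $\eps_1$ from Theorem~\ref{thm:BH} for these $r_i$ and for $\min(\kappa,\theta)$. If $\eps$ is small enough, the singular vectors $e_1,\ldots,e_d$ of $A$ satisfy the first hypothesis of that theorem. The box $RQ$ has sides $e^{-\lambda_iT}$, and $\mathrm{Leb}(Q)=R^{-d}$.

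Cut $\R^d$ into cubes of diameter $R/2$, and consider one of positive mass. Restrict $m$ to it, center it at the origin, shrink it by the factor $R$, and divide by $KR^\beta$. We obtain a measure $m'$ on $B(0,1/2)$, of mass $a\leq1$, such that $m'(B(x,r))\leq r^\beta$ for $r\in[\delta,1]$.

Let $m'_1,\ldots,m'_l$, with $l=\lceil1/a\rceil$, be translates of $m'$ by independent uniform vectors of $B(0,1/2)$. For a ball $B$ of radius $r\in[\delta,1]$, the variables $m'_j(B)/r^\beta$ are independent and lie in $[0,1]$. Their expectations add up to at most $Clar^{d-\beta}\leq C$. So their sum has a bounded exponential moment, and it exceeds $\delta^{-\eps_1/2}$ with probability at most $C\exp(-\delta^{-\eps_1/2})$. Only polynomially many balls in $1/\delta$ need to be tested. Hence, for some choice of translates, $\sum_jm'_j$ satisfies the second hypothesis of Theorem~\ref{thm:BH}.

With probability at least $1-\delta^{\eps_1}$ in $A$, the theorem provides a set $E$. For at least one $j$, we have $m'_j(\R^d\setminus E)\leq\delta^{\eps_1}/l\leq a\delta^{\eps_1}$. In the original cube, keep the part of $m$ that corresponds to $m'_j|_E$. For the remaining values of $A$, keep nothing. Summing over the cubes defines $m_A$, with $\E|m-m_A|\leq2\delta^{\eps_1}|m|$.

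Each translate of $RQ$ meets a bounded number of cubes, so its $m_A$-measure is at most $CKR^\beta\delta^{\eps_1}R^{-\beta}=CK\delta^{\eps_1}$. Finally, $A^{-1}B(0,10)$ is covered by $Ce^{d\eps T}$ translates of $RQ$. The lemma follows when $(d+1)\eps<2\lambda_1\eps_1$.\qed

\end{document}
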